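# Families of K3 surfaces in characteristic $p$ whose Picard number jumps only finitely often

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Green and Oguiso, the Picard number jumps infinitely often in every non-isotrivial family of complex K3 surfaces. This fails in characteristic $p$. We classify the exceptions over $\overline{\mathbb F}_p$, for $p$ odd. Apart from supersingular families, they are exactly the reductions of K3 surfaces for which a refinement of the Artin–Mazur inequality by real multiplication is an equality. Exactly 23 pairs (Picard number, height) occur. We also prove a necessary and sufficient crystalline criterion in every positive characteristic, with no hypothesis on the Picard lattice.

## 1. Introduction

Let $f:X\to C$ be a smooth proper family of K3 surfaces over a smooth connected curve over an algebraically closed field $k$. Let $\rho$ be the Picard number of the geometric generic fibre $X_{\bar\eta}$. Let $\mathrm{NL}(f)\subset C(k)$ be the set of points where the Picard number exceeds $\rho$. We call $f$ *isotrivial* if $X_{\bar\eta}$ can be defined over $k$.

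Over $\mathbb C$, a complete family with constant Picard number is isotrivial [BKPS]. More strongly, Green and Oguiso [Og] showed that $\mathrm{NL}(f)$ is dense whenever $f$ is non-isotrivial. Both [BKPS] and [Og] note that supersingular families are counterexamples in characteristic $p$.

From now on $k$ has characteristic $p>0$, and $h$ is the height of $X_{\bar\eta}$. If $h=\infty$, then $\rho=22$ and $\mathrm{NL}(f)$ is empty. If $h<\infty$, the slopes of $H^2_{\rm cris}$ are $1-\frac1h,\,1,\,1+\frac1h$, with multiplicities $h,\,22-2h,\,h$. We call $f$ **split** if the $F$-isocrystal $H^2_{\rm cris}(X_\eta)$ over $k(C)$ has a direct summand of rank $22-2h$ and pure slope $1$. Such a summand always exists over the perfection of $k(C)$.

### Previous results

These concern non-isotrivial families over $\overline{\mathbb F}_p$. If $\rho$ is odd, every closed fibre jumps by parity.

* Chai–Oort [CO] proved that $\mathrm{NL}(f)$ is infinite for ordinary Kummer surfaces of products of elliptic curves.
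* Maulik–Shankar–Tang [MST] and Tayou [Tay] proved this when $h=1$, $p\ge5$ and $p\nmid\operatorname{disc}\operatorname{Pic}X_{\bar\eta}$.
* The strongest result is due to Jiang–Shankar–Yang [JSY]. For $p$ odd and $p\nmid\operatorname{disc}\operatorname{Pic}X_{\bar\eta}$, they prove that $\mathrm{NL}(f)$ is infinite unless the family splits. (They express splitting through the enlarged formal Brauer group.) They deduce that it is infinite if the monodromy is maximal and $\rho+2h<22$.

Families with $\rho+2h=22$ have finite $\mathrm{NL}(f)$, and [JSY, §1.3] gives further examples using real multiplication. These results leave open which families are split.

### New results

Fix a primitive polarization $\xi$ of $X_{\bar\eta}$, and let $k=\overline{\mathbb F}_p$. A *lift* is a deformation $Y$ of $(X_{\bar\eta},\xi)$ over a complete discrete valuation ring $R$ of characteristic $0$ with residue field $\overline{k(C)}$, together with an isomorphism $\overline{\operatorname{Frac}R}\cong\mathbb C$.

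Let $T$ be the rational transcendental lattice of $Y_{\mathbb C}$. Let $E$ be a totally real field of Hodge endomorphisms of $T$; we allow $E=\mathbb Q$. The action on $H^{2,0}$ embeds $E$ in $\overline{\operatorname{Frac}R}$, and so determines a place $\mathfrak p\mid p$. We shall see that
$$2h\le [E_{\mathfrak p}:\mathbb Q_p]\cdot\dim_ET. \tag{1}$$
For $E=\mathbb Q$ this is the Artin–Mazur bound.

**Theorem 1.** *Let $k=\overline{\mathbb F}_p$ with $p$ odd, and let $f$ be non-isotrivial with $h<\infty$. Then $\mathrm{NL}(f)$ is finite if and only if equality holds in (1) for some lift $Y$ and some $E$. In that case $Y$ can be chosen with Picard number $\rho$.*

**Theorem 2.** *Under the same hypotheses, $\mathrm{NL}(f)$ is infinite unless $\rho$ is even and $\gcd(h,\,11-\rho/2)>1$, that is, unless $(\rho,h)$ appears in this table.*

| $\rho$ | 2 | 4 | 6 | 8 | 10 | 12 | 14 | 16 | 18 |
|---|---|---|---|---|---|---|---|---|---|
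| $h$ | 2, 4, 5, 6, 8, 10 | 3, 6, 9 | 2, 4, 6, 8 | 7 | 2, 3, 4, 6 | 5 | 2, 4 | 3 | 2 |

*Each of these 23 pairs is realized, for infinitely many $p$, by a non-isotrivial family with finite $\mathrm{NL}(f)$.*

**Theorem 3.** *Let $k$ be any algebraically closed field of characteristic $p>0$, and let $f$ be non-isotrivial with $h<\infty$. Then $\mathrm{NL}(f)$ is finite if and only if $f$ is split.*

**Corollary 4.** *Over any such $k$:*

1. *A non-isotrivial, generically ordinary family has infinite $\mathrm{NL}(f)$.*
2. *If $C$ is complete and all geometric fibres, including the generic one, have the same Picard number, then $f$ is isotrivial or supersingular.*

Theorems 1 and 2 are the main new results. They assume nothing about monodromy or discriminants. Under the hypotheses of [JSY], one implication of Theorem 3 is their theorem. Our proof is independent of theirs. It replaces their analysis of the decay of special endomorphisms by a single inequality, Proposition 3.3.

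Several ideas are borrowed. The comparison of local and global intersection numbers comes from [CO, MST]. The use of global bounds to control high tangencies comes from [SSTT, MST]. That splitting produces extra endomorphisms of the Kuga–Satake variety was observed in [JSY]. Our lifts are modelled on those of [NO, IIK].

## 2. Set-up

### 2.1. The Shimura variety

We use the integral models of [Kis, MP16, KMP]; see also [HMP, §§6–7].

Let $(L,Q)$ be an even unimodular lattice of signature $(n-2,2)$, with $n\ge12$ and $Q(x)=(x,x)/2$. Fix an odd prime $\ell\ne p$. Choose a neat level that is hyperspecial at $p$, preserves $L\otimes\widehat{\mathbb Z}$, and acts trivially on $L/\ell L$. Let $S$ be the smooth integral model over $W=W(\overline{\mathbb F}_p)$ of the associated GSpin Shimura variety.

The scheme $S$ carries the Kuga–Satake abelian scheme $\mathcal A$. In each cohomology theory, put $H=H^1(\mathcal A)$. There is a self-dual subobject $\mathbb L\subset\operatorname{End}H$ of rank $n$. The bundle $\omega=\mathrm{Fil}^1\mathbb L_{\rm dR}$ is an isotropic line, with $\mathrm{Fil}^0\mathbb L_{\rm dR}=\omega^\perp$ and $\mathrm{Fil}^1H_{\rm dR}=\ker\omega$.

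An endomorphism of $\mathcal A$ is *special* if its realizations lie in $\mathbb L$. Over a connected base the special endomorphisms form a positive definite lattice, with $x\circ x=Q(x)$. This lattice maps to $L/\ell L$. The kernel consists of the multiples of $\ell$, since an endomorphism killing $\mathcal A[\ell]$ is divisible by $\ell$.

For $m>0$, special endomorphisms with $Q(x)=m$ and image $\mu\in L/\ell L$ define an effective Cartier divisor $Z(m,\mu)$. It is flat over $W$.

### 2.2. Slopes and splitting

At a point with values in an algebraically closed field $K$ of characteristic $p$, the crystal $\mathbb L_{\rm cris}$ gives a self-dual $W(K)$-lattice $M_K$. There is a $\sigma$-linear Frobenius $\varphi$ on $M_K[1/p]$, and $\mathrm{Fil}^i$ is the reduction of $\{x\in M_K:\varphi x\in p^iM_K\}$.

Either all slopes are $0$, and the point is *supersingular*, or the point has a finite height $h$. In the second case there is a Newton–Hodge decomposition [Ka]
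$$M_K=M_-\oplus M_0\oplus M_+ .$$
Here $\varphi M_0=M_0$. The modules $M_\pm$ are isotropic, dual to each other, and orthogonal to $M_0$. Moreover
$$M_+=\bigoplus_{j=0}^{h-1}W(K)e_j,\qquad e_j=\varphi^je_0,\qquad \varphi^he_0=pe_0 .$$
The vector $\theta=e_{h-1}\bmod p$ generates $\omega$. It is independent of the choice of $e_0$ up to a $(p^h-1)$-th root of unity.

Fix a non-constant map $C\to S_k$ of finite generic height $h$. After a finite étale cover, all endomorphisms of $\mathcal A_{\bar\eta}$ are defined over $C$. Let $\Lambda$ be the lattice of special ones. A *jump* is a closed point where the lattice of special endomorphisms has larger rank than $\Lambda$. We call $C$ *split* if the projector $\pi_0$ onto $M_0$ is an endomorphism of the $F$-isocrystal $\mathbb L_{\rm cris}$ over $k(C)$.

Let $R$ be $k[[t]]$ or a field with $p$-basis $t$. Let $\tilde R$ be its $p$-adic lift, with $\sigma(t)=t^p$. Every element of $W(R^{\rm perf})$ has a unique expansion
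$$\sum_{a\in\mathbb Z[1/p]\cap[0,1)}t^ac_a,\qquad c_a\in\tilde R,\quad c_a\to0\ \ p\text{-adically}. \tag{2}$$
The projector $\pi_0$ is defined over the perfection. Splitting means that its terms with $a\neq0$ vanish and that it is horizontal. So splitting can be tested after any field extension in which $t$ remains a $p$-basis. This includes separable algebraic extensions and completions $k(C)\subset k((t))$.

Lifts $y\in S(R)$ of $\bar\eta$ are defined as in §1. For such a lift, let $V$ be the rational Hodge structure given by $\mathbb L$, and let $T\subset V$ be the orthogonal complement of the Hodge classes.

**Theorem 2.1.**

(a) *$C$ has finitely many jumps if and only if it is split. In that case every jump is supersingular, and some point of the smooth compactification $\bar C$ maps to a supersingular point of $S$.*

(b) *Let $k=\overline{\mathbb F}_p$ with $p$ odd. Then $C$ is split if and only if equality holds in (1) for some lift $y$ and some totally real $E\subset\operatorname{End}_{\rm Hdg}T$. One can choose $y$ so that all of $\Lambda$ lifts.*

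### 2.3. Passing to K3 surfaces

Take $L$ of signature $(26,2)$. Embed the primitive K3 lattice in $L$, with its sign reversed, and let $\Lambda_0$ be the complement. We use the following properties of the Kuga–Satake map; see [MP15], and for $p=2$ also [KMP, Appendix], [IIK] and [LS, §3].

* After adding level structure, the smooth locus of the moduli space of primitively polarized K3 surfaces maps étale to the scheme of points of $S$ equipped with special endomorphisms $\Lambda_0$. This locus contains all points of finite height.
* As Hodge structures and as $F$-isocrystals, $\mathbb L=H^2_{\rm prim}(1)\oplus\Lambda_0$ rationally.
* At a geometric point $s$, the special endomorphisms have rank $\rho(X_s)-1+\operatorname{rk}\Lambda_0$.

Shrinking $C$ and taking finite étale covers affect neither splitting nor the finiteness of $\mathrm{NL}(f)$. Hence **Theorem 2.1 implies Theorems 1 and 3.**

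## 3. A local inequality

Choose a smooth projective toroidal compactification $\bar S$ of $S$ [MP19]. The map extends to $\bar C\to\bar S$, so points of $\bar C$ are either *interior* or *boundary* points. We refine the cone decomposition so that it contains the ray determined by each boundary point. Each boundary point then maps to a stratum of codimension one.

The bundle $\omega$ extends to $\bar S$. A power of it comes from an ample bundle on the minimal compactification, so its degree $\deg\omega$ on $\bar C$ is positive.

Fix $P\in\bar C$ with uniformizer $t$. Let $K$ be an algebraic closure of $k((t))$, with valuation ring $O$ and $v(t)=1$. Put $\mathfrak S=W(k)[[t]]$ and $A=W(O)$, and map $\mathfrak S\to A$ by $t\mapsto[t]$.

If $P$ is interior, let $M_{\mathfrak S}$ be the value of $\mathbb L_{\rm cris}$ on $\mathfrak S$. At the boundary, $H$ extends to a logarithmic Dieudonné crystal. The projector onto $\mathbb L$ extends after inverting $p$, and $\omega$ is a subbundle of the extension of $\operatorname{End}H_{\rm dR}$ [MP19, §§1.3, 4.3]. There we let $M_{\mathfrak S}$ be the saturated submodule of $\operatorname{End}H(\mathfrak S)$ cut out by this projector.

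In both cases $M=M_{\mathfrak S}\otimes A$ is free, $\varphi$ is bijective on $M[1/p]$, and
$$M=M[1/p]\cap M_K .$$

**Lemma 3.1.** *Let $c\in W(K)$. If all $\sigma^{hj}(c)$, $j\ge0$, lie in one finitely generated $A$-submodule of $W(K)$, then $c\in A$.*

*Proof.* Suppose $p^i[c_i]$ is the first non-integral term in the Teichmüller expansion of $c$. Modulo $p^{i+1}$, the submodule lies in $[t^{-a}]A$ for some $a$. Then $t^ac_i^{p^{hj}}\in O$ for all $j$, which is impossible. ∎

**Lemma 3.2.** *Every $e_j$ lies in $M$. Hence the order $v_P(\theta)$ of $\theta$ as a section of $\omega$ is nonnegative, and*
$$\sum_{P\in\bar C}v_P(\theta)=\deg\omega. \tag{3}$$

*Proof.* The operator $p\varphi^{-h}$ preserves $M_K$, hence $M$, and it fixes $e_j$. So the $A$-span of the coordinates of $e_j$ in a basis of $M$ is stable under $\sigma^h$. Lemma 3.1 gives $e_j\in M$. Formula (3) holds because a power of $\theta$ is a nonzero rational section of the same power of $\omega$ on $\bar C$. ∎

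For interior $P$, let $L_{P,r}$ be the lattice of special endomorphisms over $k[t]/t^r$. The covolume of a lattice is the square root of its discriminant. Put
$$w_{P,r}=\begin{cases}\operatorname{covol}(L_{P,r})^{-1}&\text{if }\operatorname{rk}L_{P,r}=n,\\0&\text{otherwise,}\end{cases}\qquad w_P=\sum_{r\ge1}w_{P,r}.$$

**Proposition 3.3.** *Let $P$ be interior with $\operatorname{rk}L_{P,1}=n$. Then $w_P\le v_P(\theta)$. If equality holds, then $U:=M_0^{\varphi=1}$ lies in $M_{\mathfrak S}$, and $C$ is split.*

*Proof.* **Step 1: a chain of lattices.** For $j\geq0$ put
$$N_j=M\cap\varphi^{-1}M\cap\dots\cap\varphi^{-j}M=M\cap(\varphi^{-j}M_-\oplus M_0\oplus M_+).$$
Then $N_{j+1}=N_j\cap\varphi^{-1}N_j$ and
$$\varphi N_{j+1}=N_j\cap\varphi N_j=M\cap(\varphi^{-j}M_-\oplus M_0\oplus\varphi M_+).$$

Suppose $N_j$ is free. Its quotients by $N_{j+1}$ and by $\varphi N_{j+1}$ are nonzero finitely generated $O$-submodules of $K$-lines. So there are $A$-linear surjections
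$$\alpha_j,\beta_j:N_j\to O,\qquad\ker\alpha_j=N_{j+1},\qquad\ker\beta_j=\varphi N_{j+1}.$$
In a suitable basis, $N_{j+1}$ is obtained from $N_j$ by multiplying one basis vector by $p$. By induction every $N_j$ is free, and its image in $M_k=M\otimes_AW(k)$ has colength $j$.

For $j\ge1$, comparing kernels gives nonzero $a_j,b_j\in O$ with
$$\alpha_{j-1}(\varphi x)=a_j\,\alpha_j(x)^p,\qquad\beta_{j-1}(x)=b_j\,\beta_j(x)\qquad(x\in N_j).$$
Both $O/a_j$ and $O/b_j$ are isomorphic to $N_{j-1}/(N_j+\varphi N_j)$. Therefore
$$v(a_j)=v(b_j)=:\varepsilon_j .$$
Put $\varepsilon=\sum_j\varepsilon_j$ and $N_\infty=\bigcap N_j=M\cap(M_0\oplus M_+)$. Then
$$v(\beta_0(z))\ge\varepsilon\qquad(z\in N_\infty). \tag{4}$$

The $\sigma^{-1}$-linear map $p\varphi^{-1}\bmod p:M\to\omega\otimes O$ kills $\ker\beta_0$ and sends $e_0$ to $\theta$. Since $e_0\in N_\infty$, we obtain
$$\varepsilon\le v(\beta_0(e_0))\le p\,v_P(\theta). \tag{5}$$

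**Step 2: the inequality.** Say that $x\in M$ has *precision* $\tau>0$ if $\varphi x-x\in[t^\tau]M[1/p]$. An element of $L_{P,r}$ has a $\varphi$-invariant realization in $M_{\mathfrak S}/t^r$, which lies in $\mathrm{Fil}^0$ modulo $p$. It is therefore represented by an element of $N_1$ of precision $r$.

Suppose $x\in N_j$ has precision $\tau>\varepsilon_j$. The module $N_{j-1}$ is free and $A/[t^\tau]$ has no $p$-torsion, so $\varphi x-x\in[t^\tau]N_{j-1}$. Applying $\alpha_{j-1}$ gives
$$v(\alpha_j(x))\ge(\tau-\varepsilon_j)/p>0.$$
Choose $g\in N_j$ with $\alpha_j(g)=1$. Then $x-[\alpha_j(x)]g$ lies in $N_{j+1}$, has precision $(\tau-\varepsilon_j)/p$, and has the same image as $x$ in $M_k$.

Put $R_0=0$ and $R_j=\varepsilon_1+p\varepsilon_2+\dots+p^{j-1}\varepsilon_j$. By induction, if $r>R_{j-1}$, the image of $L_{P,r}$ in $M_k$ lies in a sublattice of colength $j$. As $M_k$ is self-dual, $p^{2j}$ then divides the discriminant of $L_{P,r}$ when its rank is $n$. Thus $w_{P,r}\le p^{-j}$, and
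$$w_P=\int_0^\infty w_{P,\lceil r\rceil}\,dr\le\sum_{j\ge1}p^{-j}(R_j-R_{j-1})=\frac{\varepsilon}{p}\le v_P(\theta). \tag{6}$$

**Step 3: equality forces $U\subset M$.** Assume $w_P=v_P(\theta)$. By (4)–(6), $\beta_0(e_0)$ divides $\beta_0(z)$ for every $z\in N_\infty$. So $z=[c]e_0+\varphi z'$ with $c\in O$ and $z'\in N_\infty$.

Iterating, the projection of $z$ to $M_+$ is a $p$-adically convergent sum $\sum_j[c_j]\varphi^je_0$ with $c_j\in O$. This sum lies in $M$. Hence
$$N_\infty=(M\cap M_0)\oplus(M\cap M_+).$$
Now $N_\infty$ is cut out of $M$ by the equations $(z,e_j)=0$, whose coefficients lie in $A$. So it spans $(M_0\oplus M_+)[1/p]$. It follows that $M\cap M_0$ spans $M_0[1/p]$.

The module $M\cap M_0$ is stable under $\varphi^{\pm1}$. Apply Lemma 3.1 to the coordinates of its elements in a basis of $U$; these coordinates lie in the images of $A$-linear maps $M\to W(K)$. We get $M\cap M_0\subset U\otimes A$.

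By Cramer's rule, $cU\subset M$ for some nonzero $c\in A$. After dividing by a power of $p$, its reduction $\bar c\in O$ is nonzero. Applying $\varphi^{-j}$ gives $\sigma^{-j}(c)U\subset M$ for all $j\ge0$.

Let $b\in W(K)$ be a coordinate of an element of $U$ in a basis of $M$. Then $v(\bar b)\ge-v(\bar c)/p^j$ for all $j$, so $\bar b\in O$. Repeating with $(b-[\bar b])/p$ shows that $b\in A$. Thus $U\subset M$.

**Step 4: descent to $\mathfrak S$.** The map $U\to M_k$ preserves a nondegenerate pairing, so it is injective. The group $\operatorname{Aut}(K/k((t)))$ preserves $U$ and acts trivially on $M_k$, so it fixes $U$. Hence $U\subset M_{\mathfrak S}\otimes W(k[[t]]^{\rm perf})$.

Using (2), write $u\in U$ as $\sum_{j\ge0}u_j$, where $u_j$ collects the exponents with exact denominator $p^j$. Then $u_j\to0$ $p$-adically, and $u_j=\varphi u_{j+1}$ for $j\ge1$.

Suppose $u_1\neq0$. Let $z\in M_k$ be its lowest nonzero coefficient as a series in $t^{1/p}$. The lowest coefficient of $u_{j+1}$ is $\varphi^{-j}z$, so $\varphi^{-j}z\to0$. This is impossible, because $M_k[1/p]$ is spanned by the $\varphi$-invariant lattice $L_{P,1}$. Therefore $u=u_0\in M_{\mathfrak S}$.

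Finally write $\nabla u=g\,dt$. Then $g=pt^{p-1}\varphi(g)$, which forces $g=0$. So the orthogonal projector onto $U$ is defined over $\mathfrak S$ and is horizontal. By §2.2, $C$ is split. ∎

## 4. Intersection numbers

Let $\bar Z(m,\mu)$ be the closure of $Z(m,\mu)$ in $\bar S$.

**Proposition 4.1.** *For each $\mu\in L/\ell L$, as $y\to0^+$,*
$$\sum_{m>0}(\bar Z(m,\mu)\cdot\bar C)\,e^{-2\pi my}\sim\ell^{-n}y^{-n/2}\deg\omega .$$

*Proof.* Numerical equivalence of divisors specializes, so it suffices to prove the corresponding limit in $H^2(\bar S(\mathbb C),\mathbb R)$. The even lattice $(\ell L,Q/\ell)$ has discriminant group $L/\ell L$. Put
$$\Phi(\tau)=-[\omega]\,\mathfrak e_0+\sum_{m,\mu}[\bar Z(m,\mu)]\,q^{m/\ell}\,\mathfrak e_\mu .$$

By [EGT, Theorem 1.2], $\Phi$ transforms with weight $n/2$ under the Weil representation after one adds finitely many boundary classes multiplied by series $\Theta F^+$ and $\Theta'E_2$. Here $\Theta$ and $\Theta'$ are theta series of definite lattices of ranks $n-3$ and $n-4$. The series $F^+$ is the holomorphic part of a harmonic Maass form $F=F^++F^-$ of weight $3/2$. The formula in [EGT, §2.3] gives
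$$F^-(iy)\ll y^{-1/2}\sum_{j\in\mathbb Z}e^{-cj^2y}\qquad\text{for some }c>0.$$

Both $F$ and $E_2-3/(\pi y)$ transform as modular forms. We may therefore replace $F^+$ by $-F^-$ and $E_2$ by $3/(\pi y)$. The new correction term tends to $0$ as $y\to\infty$, and it is $O(y^{-(n-1)/2})$ as $y\to0$.

The transformation law under $\tau\mapsto-1/\tau$ now gives
$$y^{n/2}\Phi_\mu(iy)\to\zeta\,\ell^{-n/2}[\omega],\qquad|\zeta|=1.$$
Effectivity of the divisors forces $\zeta=1$. Replace $y$ by $\ell y$. ∎

**Proposition 4.2.** *For every $P\in\bar C$ there are positive definite lattices $L_{P,1}\supset L_{P,2}\supset\cdots$, with intersection $L_{P,\infty}$, and a homomorphism $L_{P,1}\to L/\ell L$, such that:*

(a) *$L_{P,r}/\ell L_{P,r}\to L/\ell L$ is injective for $1\le r\le\infty$;*

(b) *the multiplicity at $P$ of the pull-back of $\bar Z(m,\mu)$, possibly infinite, is*
$$\sum_{r\ge1}\#\{x\in L_{P,r}:Q(x)=m,\ x\mapsto\mu\};$$

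(c) *if $P$ is a boundary point, then $\operatorname{rk}L_{P,1}<n$.*

*Proof.* At interior points take the lattices of §3. The claims follow from §2.1.

At the boundary we use the description in [Tay, §2], and include the argument because we need level $\ell$. Let $B$ be the stratum containing the image of $P$. It corresponds either to a primitive isotropic plane $I\subset L$, or to a primitive isotropic line $I$ with a negative ray in $I^\perp/I$. Put $L_B=I^\perp$ in the first case. In the second, let $L_B$ consist of the vectors of $I^\perp$ orthogonal to the ray. Then $L_B/I$ is positive definite of rank less than $n$.

For a period point $z$ put
$$G_z=\mathbb C/(\ell I,z),\qquad\chi_x(z)=(x,z)\in G_z .$$
This defines a group $G$ over $B_{\mathbb C}$, which is an elliptic curve or $\mathbb G_m$. It also defines a homomorphism $\chi:L_B/\ell I\to G(B_{\mathbb C})$, which identifies $I/\ell I$ with $G[\ell]$.

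Among the hyperplanes $x^\perp$ with $Q(x)=m$, only those with $x\in L_B$ approach $B$. So near $B(\mathbb C)$ the divisor $\bar Z(m,\mu)$ is the pull-back from $B$ of
$$\sum_{x\in L_B/\ell I,\ Q(x)=m,\ x\mapsto\mu}\{\chi_x=0\}. \tag{7}$$

These charts extend over $W$ by [MP19, Theorem 4.1.5]; see [HMP, §8] and [Tay, §2.3]. The stratum $B$ is a torsor under a torus, or under an abelian scheme over a modular curve. The completion of $\bar S$ along $B$ is that of a line bundle on $B$ along its zero section. Up to torsion translation, the $\chi_x$ are characters or homomorphisms of abelian schemes. They extend over $W$, and for $x\notin I$ they remain non-constant modulo $p$. Thus (7) is flat over $W$.

We check that (7) still describes $\bar Z(m,\mu)$ integrally. First, $\bar Z(m,\mu)$ contains no component of the special fibre of $B$. Indeed, each of its components is the image of a toroidal compactification of a smaller Shimura variety of Hodge type. The boundary of that compactification is flat over $W$ by [MP19, Theorem 4.1.5], which allows any level at $p$. Its special fibre therefore has too small a dimension.

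Now take a formal chart $\operatorname{Spf}R[[q]]$ with $R/p$ a domain. Let $F\in R[[q]]$ and $F_0\in R$ be equations of $\bar Z(m,\mu)$ and of (7). The complex description gives $F=F_0u$ with $u\in R[1/p][[q]]^\times$. Since $p\nmid F_0$, all coefficients of $u$ lie in $R$. By the previous paragraph $p\nmid u(0)$. So $u$ is a unit of $R[[q]]$.

Define
$$L_{P,r}=\{x\in L_B/\ell I:\ \chi_x\text{ vanishes on }k[t]/t^r\}.$$
These groups meet $I/\ell I$ trivially, so they are positive definite, and (b) and (c) hold.

For (a), suppose $x\in L_{P,r}$ maps to $0$. Then $x=\ell x'$ in $L_B/\ell I$. On $k[t]/t^r$ the section $\chi_{x'}$ is $\ell$-torsion, so it equals $\chi_i$ for some $i\in I$. Hence $x=\ell(x'-i)\in\ell L_{P,r}$. The same argument works over $k[[t]]$. ∎

## 5. Proof of Theorem 2.1(a)

Set $w_{P,r}=w_P=0$ at boundary points.

**Proposition 5.1.** *If $C$ has finitely many jumps, then $\deg\omega=\sum_Pw_P$.*

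*Proof.* Put $d=n-\operatorname{rk}\Lambda\ge2$ and $\kappa=1-\ell^{-d}$. Call a class in $L/\ell L$ *admissible* if it is not in the image of $\Lambda$, and call a vector admissible if its class is. The proportion of admissible classes is $\kappa$.

Put $\Lambda_P=L_{P,\infty}$. By Proposition 4.2(b), a class $\mu\ne0$ is in the image of $\Lambda_P$ exactly when $C$ is contained in some $\bar Z(m,\mu)$. So $\Lambda_P$ has the same image as $\Lambda$. By Proposition 4.2(a) it has the same rank. Only finitely many $P$ therefore have admissible vectors.

For $x\in L_{P,1}$, let $x^\flat$ be its orthogonal projection to $\Lambda_P^\perp$. Define measures on $(0,\infty)$ by
$$\nu_P=\frac1{\operatorname{covol}\Lambda_P}\sum_{r\ge1}\ \sum_{\substack{x\in L_{P,r}/\Lambda_P\\ x\text{ admissible}}}\delta_{Q(x^\flat)},\qquad\nu=\sum_P\nu_P .$$
Poisson summation gives, uniformly in $x$ as $y\to0$,
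$$\sum_{\lambda\in\Lambda_P}e^{-2\pi yQ(x+\lambda)}\sim\frac{y^{-(n-d)/2}}{\operatorname{covol}\Lambda_P}\,e^{-2\pi yQ(x^\flat)} .$$
Summing Proposition 4.1 over admissible $\mu$ yields
$$\int e^{-2\pi yu}\,d\nu(u)\sim\kappa\,y^{-d/2}\deg\omega.$$
By Karamata's Tauberian theorem, as $B\to\infty$,
$$\nu((0,B^2])\sim\kappa\,c_d\,B^d\deg\omega,\qquad c_d=\frac{(2\pi)^{d/2}}{\Gamma(1+d/2)}. \tag{8}$$
In particular $\nu(\{B^2\})=o(B^d)$.

Fix $P$. For fixed $r$, counting lattice points shows that the $r$-th term of $\nu_P((0,B^2])$ is
$$(\kappa\,c_d\,w_{P,r}+o(1))B^d.$$
The factor $\kappa$ comes from Proposition 4.2(a). It remains to show that large $r$ contribute little.

Let $\lambda_r^2$ be the minimum of $Q$ on the nonzero vectors of the lattice $L_{P,r}^\flat$, with $\lambda_r=\infty$ if there are none. A shortest vector is not divisible by $\ell$. So its preimages in $L_{P,r}$ are admissible, by Proposition 4.2(a). They also lie in every $L_{P,r'}$ with $r'\le r$, so $\nu(\{\lambda_r^2\})\gg r$. By (8),
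$$r=o(\lambda_r^d).$$

The fibres of $L_{P,r}/\Lambda_P\to L_{P,r}^\flat$ have bounded size. Hence the $r$-th term vanishes if $\lambda_r>B$, and otherwise it is
$$\ll(B/\lambda_r)^{d-1}+w_{P,r}B^d .$$
The first summand is the packing bound, used when the vectors in the ball span a space of dimension less than $d$. The second is the volume bound, used when they span dimension $d$.

Given $\epsilon>0$, choose $r_0$ so that $r\le\epsilon\lambda_r^d$ for $r>r_0$ and $\sum_{r>r_0}w_{P,r}<\epsilon$. The second condition can be met by Proposition 3.3. The terms with $r>r_0$ then contribute
$$\ll\sum_{r\le\epsilon B^d}B^{d-1}(\epsilon/r)^{1-1/d}+\epsilon B^d\ll\epsilon B^d .$$
Thus $\nu_P((0,B^2])=(\kappa\,c_d\,w_P+o(1))B^d$. Sum over $P$ and compare with (8). ∎

Suppose $C$ has finitely many jumps. By Proposition 5.1, Proposition 3.3 and Lemma 3.2,
$$0<\deg\omega=\sum_Pw_P\le\sum_Pv_P(\theta)=\deg\omega,$$
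and the inequality holds term by term. So $w_P=v_P(\theta)>0$ for some $P$. This point is interior and supersingular, and Proposition 3.3 shows that $C$ is split.

Conversely, suppose $C$ is split, and let $P\in C$ have finite height. Restriction of $F$-isocrystals from $k[[t]]$ to $k((t))$ is fully faithful [dJ, Theorem 1.1]. So $\pi_0$ extends over $k[[t]]$. It is integral because it is integral on $M_K$. Its image is a unit-root crystal on $k[[t]]$, hence constant.

The height at $P$ is at least $h$, so this summand is the whole slope-zero part at $P$. Every special endomorphism at $P$ therefore extends to an endomorphism of the Dieudonné crystal over $k[[t]]$. It then extends to $\mathcal A_{k[[t]]}$, by full faithfulness of the Dieudonné functor [BM], Serre–Tate theory and algebraization. Thus it lies in $\Lambda$.

All jumps are therefore supersingular, and there are finitely many such points. ∎

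## 6. Proof of Theorem 2.1(b)

Now $k=\overline{\mathbb F}_p$ and $p$ is odd. Write $M_-\oplus M_0\oplus M_+$ for the crystal at $\bar\eta$. For a lift $y$, we identify de Rham cohomology with the crystalline cohomology of $\bar\eta$ tensored with $\operatorname{Frac}R$. Over $\mathbb C$ we identify it with Betti cohomology. These identifications respect $\mathbb L$ and endomorphisms.

### 6.1. Real multiplication gives a splitting

**Lemma 6.1.** *Inequality (1) holds for every lift $y$ and every totally real $E\subset\operatorname{End}_{\rm Hdg}T$. If it is an equality, then $C$ is split.*

*Proof.* By [Za], $\operatorname{End}_{\rm Hdg}T$ is a totally real or CM field, and adjunction is complex conjugation. So $T_{\mathfrak p}=T\otimes_EE_{\mathfrak p}$ is an orthogonal direct summand of $V\otimes\mathbb Q_p$. Let $e_{\mathfrak p}$ be the projector onto it. Let $\gamma\in\operatorname{End}H\otimes\mathbb Q_p$ be the product of an orthogonal basis of $T_{\mathfrak p}$.

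The Mumford–Tate group is connected and preserves $T_{\mathfrak p}$, so it commutes with $\gamma$. Hence
$$\gamma\in\operatorname{End}(\mathcal A_{y,\mathbb C})\otimes\mathbb Q_p\subset\operatorname{End}(\mathcal A_{\bar\eta})\otimes\mathbb Q_p .$$
Conjugation by $\gamma$ acts on $\mathbb L$ as $\pm(1-2e_{\mathfrak p})$. So $e_{\mathfrak p}$ is an endomorphism of the $F$-isocrystal $\mathbb L_{\rm cris}$ over $k(C)$.

By the definition of $\mathfrak p$, the image of $e_{\mathfrak p}$ contains the Hodge line of $y$. Its kernel therefore has Hodge filtration concentrated in degree $0$. By weak admissibility the kernel has slope $0$. So $\operatorname{rk}e_{\mathfrak p}\ge2h$, and in the case of equality $1-e_{\mathfrak p}=\pi_0$. ∎

### 6.2. A supply of lifts

**Lemma 6.2.** *Let $E'$ be a field extension of $\mathbb Q_p$ inside the division algebra $\operatorname{End}(M_+[1/p],\varphi)$. There is a lift $y$ to which all of $\Lambda$ lifts, and whose Hodge line is an $E'$-stable line in $M_+\otimes\operatorname{Frac}R$.*

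*Proof.* We use Faltings' description of the deformation space [Kis, §§1.5, 2.3]. Choose a cocharacter of GSpin splitting a lift of the Hodge filtration, and let $\mathcal U$ be the opposite unipotent group. The deformation space of $\bar\eta$ in $S$ is the completion of $\mathcal U$ at the identity. On it, $H$ is the constant filtered module with Frobenius $u\circ(\varphi\otimes\sigma)$. Here $u$ is the tautological element, and $\sigma$ raises chosen coordinates to the $p$-th power.

Take the cocharacter defined by $e_{h-1}$ and its dual basis vector in $M_-$. Then $\mathcal U$ is a vector group. It has a coordinate subgroup $\mathcal U'$ given by
$$e_{h-1}\mapsto e_{h-1}+\sum_{j<h-1}t_je_j .$$
This subgroup preserves $M_\pm$ and fixes $M_0$.

Over $\widehat{\mathcal U}'$, the elements of $\Lambda\subset M_0$ commute with Frobenius and preserve the filtration. They are horizontal as in Step 4 of Proposition 3.3. So they lift, by Dieudonné and Grothendieck–Messing theory.

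The module $M_+$ is the Dieudonné module of a one-dimensional formal group $\mathcal G$ of height $h$. Over $\widehat{\mathcal U}'$, the corresponding summand of $\mathbb L$ is exactly Faltings' universal deformation of $\mathcal G$, and it contains the Hodge line.

The ring $\operatorname{End}\mathcal G$ is the maximal order, so it contains $O_{E'}$. By Lubin–Tate theory, $\mathcal G$ lifts to characteristic $0$ together with this action. Take $y$ to be the corresponding point of $\widehat{\mathcal U}'$. ∎

### 6.3. A splitting gives real multiplication

Assume $C$ is split. Descend $C$, its map to $S$, and all its generic endomorphisms to a finite field $\mathbb F_q$. Let $F$ be the function field of this model, and put
$$\mathcal R=\operatorname{End}(\mathcal A_F)\otimes\mathbb Q.$$
By §2.2, the splitting is defined over $F$.

**An involution.** The Newton cocharacter factors through GSpin. The slopes of $H$ are the numbers $\frac12+\frac1{2h}(\pm1\pm\dots\pm1)$, with $h$ signs. These are the numbers $j/h$ for $0\le j\le h$.

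Over $F^{\rm perf}$, let $\delta$ act by $(-1)^j$ on the part of slope $j/h$. It is the value at $-1$ of $h$ times the Newton cocharacter. So $\delta$ lies in GSpin, and it acts by $-1$ on $M_-\oplus M_+$ and by $+1$ on $M_0$. It therefore spans the line
$$\textstyle\bigwedge^{2h}(M_-\oplus M_+)[1/p]$$
in the Clifford algebra.

Since $C$ is split, this line is a unit-root sub-$F$-isocrystal of $\operatorname{End}H$ over $F$. Unit-root $F$-isocrystals are Galois representations, so their invariants do not change under perfection. Thus $\delta$ is defined over $F$.

For abelian varieties over finitely generated fields of characteristic $p$, one has $\operatorname{End}(\mathcal A)\otimes\mathbb Z_p=\operatorname{End}(\mathcal A[p^\infty])$ [dJ, Theorem 2.6]. With [BM], this gives
$$\delta\in\mathcal R\otimes\mathbb Q_p .$$

**Its Galois conjugates.** Choose a closed point $x$ of height $h$. Let $\pi$ be the Frobenius endomorphism of $\mathcal A_x$. Let $\mathbb T$ be the Zariski closure of $\pi^{\mathbb Z}$ in the $\mathbb Q$-group $\mathbb Q[\pi]^\times$, as in Serre's theory of Frobenius tori.

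The character group of $\mathbb T$ is generated by the eigenvalues of $\pi$. Their normalized $p$-adic valuations are the slopes, so $h$ times this valuation defines a cocharacter of $\mathbb T_{\mathbb Q_p}$. Its value at $-1$ is the specialization of $\delta$.

View $\mathcal R$ inside $\operatorname{End}(\mathcal A_x)\otimes\mathbb Q$, and put
$$\Gamma=\mathbb T[2]\cap\mathcal R^\times .$$
This is a finite commutative group scheme over $\mathbb Q$, and $\delta\in\Gamma(\mathbb Q_p)$.

Since $\pi$ normalizes $\mathbb L_{{\rm cris},x}$, so do $\mathbb T$ and $\Gamma$. The elements of $\Gamma$ are horizontal, so they normalize $\mathbb L_{\rm cris}$ over all of $C$. Hence the group algebra of $\Gamma_{\mathbb Q_p}$, which is a commutative étale $\mathbb Q_p$-algebra, acts on the $F$-isocrystal $\mathbb L_{{\rm cris},\bar\eta}$. It acts on $M_+[1/p]$ through a field $E'$.

**Lifting.** Apply Lemma 6.2 to $E'$. Every geometric point of $\Gamma$ preserves the Hodge line $\omega_y$. It therefore preserves $\mathrm{Fil}^1H_y=\ker\omega_y$.

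Let $\mathcal B\subset\mathcal R$ be the rational subspace such that $\mathcal B\otimes\overline{\mathbb Q}$ is spanned by $\Gamma(\overline{\mathbb Q})$. Its elements preserve the Hodge filtration of $y$. An endomorphism with this property has a multiple that lifts [BO, Theorem 3.15]. Hence
$$\delta\in\mathcal B\otimes\mathbb Q_p\subset\operatorname{End}(\mathcal A_y)\otimes\mathbb Q_p .$$

By comparison with de Rham cohomology, $\delta$ normalizes $V\otimes\mathbb Q_p$. It commutes with the Mumford–Tate group. So
$$e=\tfrac12(1-\operatorname{Ad}\delta)\in\operatorname{End}_{\rm Hdg}(V)\otimes\mathbb Q_p .$$
This is a self-adjoint idempotent of rank $2h$. It kills $\Lambda$ and fixes the Hodge line.

All of $\Lambda$ lifts and specialization is injective, so the Hodge classes of $V$ are exactly $\Lambda_{\mathbb Q}$. By [Za], it follows that $e\in E\otimes\mathbb Q_p$, where $E$ is the maximal totally real subfield of $\operatorname{End}_{\rm Hdg}T$.

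Since $e$ fixes the Hodge line, $ee_{\mathfrak p}=e_{\mathfrak p}$. So $\operatorname{rk}e_{\mathfrak p}\le2h$, and Lemma 6.1 gives equality in (1). This proves Theorem 2.1(b). ∎

## 7. Proofs of Theorem 2 and Corollary 4

### Theorem 2: necessity

Suppose $\mathrm{NL}(f)$ is finite. Some closed fibre has Picard number $\rho$, so $\rho$ is even by the Tate conjecture [MP15].

Take $Y$ and $E$ as in Theorem 1, with $\rho(Y)=\rho$. Then $m=\dim_ET$ divides both $22-\rho$ and $2h$.

One eigenspace of $E$ contains $H^{2,0}\oplus H^{0,2}$, so $m\ge2$. If $m=2$, the Hodge group lies in the torus $\operatorname{Res}_{E/\mathbb Q}\mathrm{SO}(T)$. Then $Y$ has complex multiplication and is defined over $\overline{\mathbb Q}$. Its reduction is defined over $\overline{\mathbb F}_p$, contradicting non-isotriviality.

So $\gcd(2h,22-\rho)\ge3$. Together with $\rho+2h\le22$, this gives the table.

### Theorem 2: existence

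Let $g=\gcd(h,11-\rho/2)\ge2$. Write $h=sg$ and $11-\rho/2=eg$, so that $s\le e$.

Choose totally real fields $E\subset E_1$ with $[E:\mathbb Q]=e$ and $[E_1:E]=g$, and a CM quadratic extension $E_2/E_1$. We require that for infinitely many $p$ there be a place $\mathfrak p$ of $E$ of degree $s$ that is inert in $E_1$ and then splits in $E_2$. Weak approximation arranges this at one unramified prime, and Chebotarev's theorem then gives infinitely many.

Every CM field of degree at most $20$ is the CM field of a complex K3 surface [Tae]. Let $Y_0$ have CM by $E_2$. It has Picard number $\rho$ and is defined over $\overline{\mathbb Q}$. Choose a primitive polarization and a level structure. The Hodge structures on $T(Y_0)$ on which $E$ still acts give a subvariety $\mathcal Y$ of the moduli space. It passes through $Y_0$, is defined over $\overline{\mathbb Q}$, and has dimension $2g-2$.

Take a large $p$ as above. Embed $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_p$ so that the action of $E$ on $H^{2,0}(Y_0)$ induces $\mathfrak p$. By [Ito], when the induced place of $E_1$ splits in $E_2$, the reduction has Picard number $22-[E_2:\mathbb Q]$ and height equal to the local degree. So the reduction $X_0$ has Picard number $\rho$ and height $sg=h$.

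Let $\mathcal Y_0$ be the special fibre of the closure of $\mathcal Y$. It has pure dimension $2g-2$, and each of its geometric points lifts to $\mathcal Y$.

Consider such a point of finite height $h'$. The algebra $E\otimes\mathbb Q_p$ acts on the part of its crystalline cohomology corresponding to $T(Y_0)$, and it commutes with Frobenius [Bl]. As in Lemma 6.1, only the $\mathfrak p$-component has nonzero slopes. So $E_{\mathfrak p}$ embeds in $\operatorname{End}(M_+[1/p],\varphi)$, a central division algebra of degree $h'$. Hence $s\mid h'$. The generizations of $X_0$ in $\mathcal Y_0$ therefore have heights among $s,2s,\dots,gs$.

On an irreducible subvariety of finite generic height, the locus of greater height is the zero set of a section of a line bundle [GK]. After cutting at most $g-1$ times, we reach an irreducible subvariety through $X_0$ of generic height $h$ and dimension at least $g-1\ge1$. Choose a curve in it through $X_0$, and normalize it.

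The resulting family is non-isotrivial of generic height $h$. Its generic Picard number is at least $\rho$ by lifting, and at most $\rho$ by specialization to $X_0$. A lift of its generic fibre to $\mathcal Y$ satisfies
$$[E_{\mathfrak p}:\mathbb Q_p]\dim_ET=s\cdot2g=2h.$$
By Theorem 1, its jump locus is finite. ∎

### Corollary 4

(1) Suppose $h=1$ and $\mathrm{NL}(f)$ is finite. Section 5 and Proposition 3.3 give a supersingular point at which
$$M_{\mathfrak S}=(U\otimes\mathfrak S)\perp M',\qquad\operatorname{rk}M'=2 .$$
The ring $\mathfrak S$ is strictly henselian, so the self-dual quadratic module $M'$ is hyperbolic. Its two isotropic lines become $M_\pm$ over $W(K)$. Frobenius therefore acts on them by $p^{\pm1}$ times units of $\mathfrak S$. This contradicts supersingularity of the special fibre.

(2) Suppose $f$ is non-isotrivial with $h<\infty$. Since $\mathrm{NL}(f)$ is empty, Theorem 2.1(a) gives a point $P$, on a finite cover of $C$, at which $\mathbb L_{\rm cris}$ is supersingular. Up to constant summands, the $F$-isocrystals $\mathbb L_{\rm cris}$ and $H^2_{\rm cris}(1)$ agree over $k((t))$. By [dJ, Theorem 1.1] they agree over $k[[t]]$. So $X_P$ is supersingular and has Picard number $22>\rho$, a contradiction. ∎
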